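\documentclass[10pt]{amsart}

\usepackage[margin = 1.0in]{geometry}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\absconv}{absconv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dbm}{d_{\mathrm{BM}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}

\title{The Sharp Order of the Banach--Mazur Distance to the Cross-Polytope}
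\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $R_1(n)$ be the largest Banach--Mazur distance from an origin-symmetric convex body in
$\R^n$ to the cross-polytope, or equivalently to the cube. We prove
$$
cn^{2/3}(\log n)^{-1/6}\le R_1(n)\le Cn^{2/3}(\log n)^{-1/6},
$$
which improves both the lower and the upper bound. We also show that, with probability at least
$1-Ce^{-cn}$, the Gaussian Gluskin polytope with $m\ge(1+\delta)n$ generators lies at distance
of order $\max\{n^{2/3}(\log m)^{-1/6},\sqrt n\}$ from the cross-polytope. The lower bound rests
on a randomized quantization and a second-moment estimate for determinants. The upper bound
rests on a penalized position of maximal determinant and a thresholded random rotation.
\end{abstract}

\maketitle

\section{Introduction}

The Banach--Mazur distance $\dbm(K,L)$ between origin-symmetric convex bodies $K,L\subset\R^n$
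is the least $\rho\ge1$ such that $T(L)\subset K\subset\rho T(L)$ for some $T\in GL(n)$. Let
$B_1^n = \conv\{\pm e_1,\ldots,\pm e_n\}$ be the cross-polytope, and put
$$
R_1(n) = \sup_K\dbm(K,B_1^n),
$$
where $K$ runs over all origin-symmetric convex bodies in $\R^n$. By duality, the same number
results if the cross-polytope is replaced by the cube. The problem of estimating it goes back
to Gr\"unbaum \cite{Grunbaum1960}.

Bourgain and Szarek \cite{BourgainSzarek1988} proved that $R_1(n) = o(n)$. The upper bound was
lowered to $Cn^{7/8}$ by Szarek and Talagrand \cite{SzarekTalagrand1989}, to $Cn^{5/6}$ by
Giannopoulos \cite{Giannopoulos1995}, and to $2n^{2/3}$ by Friedland, Naor and Youssef
\cite{FriedlandNaorYoussef2026}. The lower bounds come from the random polytopes of Gluskin
\cite{Gluskin1981}. After Szarek's bound $c\sqrt n\log n$ \cite{Szarek1990}, the exponent was
raised to $5/9$ by Tikhomirov \cite{Tikhomirov2019}, to $4/7$ by Friedland \cite{Friedland47},
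and to $5/8$ by Friedland \cite{Friedland58} and, independently, Hmadi \cite{Hmadi2026}. In
October 2026, Friedland \cite{FriedlandVariational} reached the exponent $2/3$, so that the best
estimates known to us are
$$
cn^{2/3}(\log n)^{-5/6}\le R_1(n)\le2n^{2/3}.
$$
We show that neither of them is sharp, and we determine $R_1(n)$ up to universal constants.

\begin{theorem}[The sharp order] \label{thm:main}
There are universal constants $c,C>0$ such that, for every $n\ge2$,
$$
cn^{2/3}(\log n)^{-1/6}\le R_1(n)\le Cn^{2/3}(\log n)^{-1/6}.
$$
\end{theorem}

Let $g_1,\ldots,g_m$ be independent standard Gaussian vectors in $\R^n$, and write
$$
\Gamma = [g_1 \cdots g_m],
\quad
G_m = \Gamma(B_1^m) = \absconv\{g_1,\ldots,g_m\}.
$$
The main theorem of \cite{Friedland58} bounds $\dbm(G_m,B_1^n)$ from below by
$c_\delta n^{5/8}(\log n)^{-1/8}$ when $m = \lceil(1+\delta)n\rceil$, and the lower bound of
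\cite{FriedlandVariational} concerns $m = 2n$. Our second theorem gives the order of this
distance for all $m\ge(1+\delta)n$.

\begin{theorem}[Gaussian polytopes] \label{thm:gaussian}
For every $\delta>0$ there are $c_\delta>0$ and $n_0(\delta)$ with the following property. Let
$n\ge n_0(\delta)$ and $m\ge(1+\delta)n$, and put
$$
\rho(n,m) = \max\{n^{2/3}(\log m)^{-1/6},\sqrt n\}.
$$
Then
$$
\p\left\{c_\delta\rho(n,m)\le\dbm(G_m,B_1^n)\le C\rho(n,m)\right\}\ge1-Ce^{-cn},
$$
where $c,C>0$ are universal.
\end{theorem}

From now on $n$ is assumed to be large, logarithms are natural, and $c,C$ denote positive
universal constants whose values may change. We write $\norm{\cdot}_K$ for the norm with unit
ball $K$, $P_F$ for the orthogonal projection onto $F$, and $\preceq$ for the positive
semidefinite order.

The lower bound starts from the reduction in \cite{Friedland58}, which leads to the inverse
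trace $\tr(XX^*)^{-1}$ of a basis $X = \Gamma A$. We round $A$ at random to a grid of mesh
about $1/s$. The error is much too large to be handled in operator norm, but we show that it
raises the mean of a regularized determinant by a controlled factor. As in
\cite{FriedlandVariational}, generators with a large value of $\norm{X^{-1}g_j}_2$ are an
obstacle. We measure their effect by a single number $q$ and choose $s$ in terms of $q$. The
resulting inequality then bounds $q$ itself, so no logarithm is lost. If $r$ denotes the number
of small singular values at stake, the rounding and the entropy of the grid require
$$
s\gtrsim n/r,
\quad
r^2\gtrsim ns\log m,
$$
and the distance is at least $cn/\sqrt r$.

The upper bound builds on \cite{FriedlandNaorYoussef2026}, where a basis is corrected in about
$r$ directions by averages of points of $K$. This gives distance $Cn/\sqrt r$ as long as
$r^3\lesssim n^2$. We rotate the correction at random and keep only those coefficients of the
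averages that exceed $c\sqrt{\log n}$ standard deviations. The linear part of the correction is
preserved, while its norm drops by a factor of order $\sqrt{\log n}$. The nonlinear error is
negligible on $K$, up to a subspace of small dimension, provided that the initial basis
maximizes a suitably penalized determinant. Thus both halves of the proof lead to
$$
r\asymp(n^2\log n)^{1/3},
\quad
n/\sqrt r\asymp n^{2/3}(\log n)^{-1/6}.
$$

\section{The empirical factor and the completion lemma} \label{sec:prelim}

We use the following standard facts; see \cite{DavidsonSzarek2001}. If $f$ is a
$\lambda$-Lipschitz function of a standard Gaussian vector, then
$\operatorname{Var}f\le\lambda^2$ and $\p\{f>\E f+t\lambda\}\le e^{-t^2/2}$. An $n\times l$
standard Gaussian matrix has expected operator norm at most $\sqrt n+\sqrt l$. Also, a standard
Gaussian variable $\gamma$ satisfies $\p\{|\gamma|>L\}\ge e^{-L^2}$ for all large $L$.

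\begin{lemma}[Gaussian norms] \label{lem:norms}
Let $m\ge n$, and let $\Gamma_J$ consist of the columns of $\Gamma$ indexed by $J$. With
probability at least $1-e^{-n}$,
\begin{align} \label{eq:norms}
\norm{\Gamma_J}_\op^2\le15(n+|J|\log m)
\quad\text{for every }J\subset\{1,\ldots,m\}.
\end{align}
If $m\ge n^2$, then with probability at least $1-2e^{-n}$ both \eqref{eq:norms} and
\begin{align} \label{eq:inradius}
G_m\supset\tfrac14\sqrt{\log m}\,B_2^n
\end{align}
hold.
\end{lemma}

\begin{proof}
For \eqref{eq:norms}, use concentration with $t^2 = 2n+4|J|\log m$ and sum over $J\ne\emptyset$.
For \eqref{eq:inradius}, take a $(25\sqrt n)^{-1}$-net of the sphere with at most
$(75\sqrt n)^n$ points. A given point $u$ satisfies
$\max_j|\langle g_j,u\rangle|\le\frac12\sqrt{\log m}$ with probability at most
$\exp(-m^{3/4})\le\exp(-n^{3/2})$. So, except with probability $e^{-n}$, no point of the net
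does. By \eqref{eq:norms}, $\norm{g_j}_2\le\sqrt{30n\log m}$, and hence
$\max_j|\langle g_j,u\rangle|\ge\frac14\sqrt{\log m}$ on the whole sphere.
\end{proof}

Following \cite{Friedland58}, let $\cB(K)$ be the set of invertible matrices with all columns
in $K$, and put
$$
\beta(X) = \sum_{i = 1}^n\norm{X^{-*}e_i}_2,
\quad
\beta_K = \inf_{X\in\cB(K)}\beta(X).
$$

\begin{lemma}[Empirical factor] \label{lem:empirical}
For every $\delta>0$ there is $a_\delta>0$ such that, if $n\ge n_0(\delta)$ and
$m\ge(1+\delta)n$, then $\dbm(G_m,B_1^n)\ge a_\delta\beta_{G_m}$ with probability at least
$1-Ce^{-cn}$.
\end{lemma}

\begin{proof}
Let $m_0 = \lceil(1+\delta)n\rceil$. By \cite[Lemma~2.2]{Friedland58}, with probability at
least $1-Ce^{-cn}$,
$$
\frac1{m_0}\sum_{j\le m_0}|\langle g_j,u\rangle|\ge a_\delta\norm{u}_2
\quad\text{for all }u\in\R^n.
$$
On this event, $XB_1^n\subset G_m\subset\rho XB_1^n$ implies
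$\rho\ge m_0^{-1}\sum_{j\le m_0}\norm{X^{-1}g_j}_1\ge a_\delta\beta(X)$.
\end{proof}

For a compact set $\Omega\subset\R^n$, put $\cM(\Omega) = \conv\{xx^*:x\in\Omega\}$. Every
$M\in\cM(\Omega)$ equals $\E\xi\xi^*$ for a random vector $\xi$ with finitely many values in
$\Omega$. We then write $\zeta = M^{-1/2}\xi$, the inverse being taken on the range of $M$.
Thus $\E\zeta\zeta^*$ is the orthogonal projection onto that range. Part (ii) of the next lemma
is the usual optimality condition for determinants \cite{KieferWolfowitz1960}.

\begin{lemma}[Extremal covariances] \label{lem:covariance}
Let $\Omega$ be a compact set spanning $\R^n$, and let $K = \absconv\Omega$.
\begin{enumerate}
\item[(i)] If $M\in\cM(\Omega)$, then $\norm{M^{1/2}y}_K\le\norm{y}_2$ for all $y\in\R^n$.
\item[(ii)] Let $T\succeq0$ and $\Lambda>0$, and let $M$ maximize $\det(T+\Lambda M)$ over
$\cM(\Omega)$. Then $S = T+\Lambda M$ is invertible and
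$\langle S^{-1}x,x\rangle\le\tr(S^{-1}M)$ for all $x\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $M^{1/2}y = \E\langle\zeta,y\rangle\xi$ and
$\E|\langle\zeta,y\rangle|\le\norm{y}_2$. In (ii), the maximum is positive because $\Omega$
spans $\R^n$. Differentiate $\log\det(S+t\Lambda(xx^*-M))$ at $t = 0^+$.
\end{proof}

For an $n\times n$ matrix $X$, put
$$
\sigma_K(X) = \Big(\sum_{i = 1}^n\norm{Xe_i}_K^2\Big)^{1/2}.
$$
The following is a version of the covariance completion of Friedland, Naor and Youssef
\cite[Lemma~2]{FriedlandNaorYoussef2026}, restated so as to allow an exceptional subspace.

\begin{lemma}[Completion] \label{lem:completion}
Let $K\subset\R^n$ be an origin-symmetric convex body, $t>0$ and $k\ge1$. Suppose that
$K\subset tXB_2^n+F$, where $X$ is an $n\times n$ matrix and $F$ is a subspace of dimension at
most $k$. Then
$$
\dbm(K,B_1^n)\le2t\sigma_K(X)+4k.
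$$
\end{lemma}

\begin{proof}
Put $\Lambda = k/t^2$, let $M$ maximize $\det(XX^*+\Lambda M)$ over $\cM(K)$, and put
$R = \Lambda M$. After applying a linear map to $K$, $X$ and $F$, we may assume that
$XX^*+R = I$. Then $\norm{P_{F^\perp}x}_2\le t$ on $K$, so
$$
\tr R = \tr(P_FR)+\Lambda\E\norm{P_{F^\perp}\xi}_2^2\le2k.
$$
Lemma~\ref{lem:covariance}(ii) gives $\norm{x}_2^2\le\tr R/\Lambda\le2t^2$ on $K$.

Write $X = (I-R)^{1/2}U$ with $U$ orthogonal. Let $P$ be the spectral projection of $R$ for the
interval $[1/2,1]$; its rank is at most $4k$. All singular values of $Y = X+R^{1/2}PU$ are at
least $1/\sqrt2$, so $\norm{Y^{-1}x}_2\le2t$ on $K$. By Lemma~\ref{lem:covariance}(i),
$$
\sigma_K(Y)\le\sigma_K(X)+\sqrt\Lambda\norm{PU}_\HS\le\sigma_K(X)+2k/t.
$$
In the basis $Ye_i/\norm{Ye_i}_K$, which is inscribed in $K$, the coordinates of $x\in K$ have
$\ell_1$ norm
$$
\sum_i\norm{Ye_i}_K|\langle Y^{-1}x,e_i\rangle|\le2t\sigma_K(Y).
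$$
This proves the lemma.
\end{proof}

\section{Randomized coefficient quantization} \label{sec:quantization}

Let $m\ge n$, and let $s\ge1$ be an integer. We denote by $\cA_s$ the set of $m\times n$
matrices $[a_1' \cdots a_n']$ for which there are positive integers $\alpha_1,\ldots,\alpha_n$
with
$$
\sum_{i = 1}^n\alpha_i^2\le4n,
\quad
a_i'\in(s\alpha_i)^{-1}\mathbb Z^m\cap2\alpha_iB_1^m.
$$
The next lemma combines the exact quantization of \cite[Lemma~3.1]{Friedland58} with Maurey's
empirical method \cite{Pisier1981}.

\begin{lemma}[Randomized quantization] \label{lem:quantization}
We have $|\cA_s|\le m^{17ns}$, and $\norm{A'}_\HS^2\le16n$ for all $A'\in\cA_s$. If
$A = [a_1 \cdots a_n]$ satisfies $\sum_i\norm{a_i}_1^2\le n$, then there is a random matrix
$A'\in\cA_s$ with independent columns such that $\E A' = A$ and
\begin{align} \label{eq:covariance}
\operatorname{Cov}(a_i')\preceq s^{-1}\diag(p_{i1},\ldots,p_{im}),
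\quad
0\le p_{ij}\le1/s,
\quad
\sum_jp_{ij}\le1.
\end{align}
\end{lemma}

\begin{proof}
Since $\sum_i\alpha_i\le2n$, there are at most $4^n$ sequences $(\alpha_i)$. The vector
$s\alpha_ia_i'$ is a sum of $2s\alpha_i^2$ elements of $\{0,\pm e_1,\ldots,\pm e_m\}$. Hence
$|\cA_s|\le4^n(2m+1)^{8ns}\le m^{17ns}$. Also $\norm{A'}_\HS^2\le4\sum_i\alpha_i^2\le16n$.

Given $A$, take $\alpha_i = \lfloor\norm{a_i}_1\rfloor+1$, so that $\sum_i\alpha_i^2\le4n$. Fix
$i$ and put $s_i = s\alpha_i^2$. Rounding every coordinate towards zero gives
$$
a_i/\alpha_i = b+u,
\quad
b\in s_i^{-1}\mathbb Z^m,
\quad
\norm{b}_1+\norm{u}_1\le1,
\quad
\norm{u}_\infty\le1/s_i.
$$
Consider the random vector that equals $\sgn(u_j)e_j$ with probability $|u_j|$, and equals $0$
with the remaining probability. Let $u'$ be the average of $s_i$ independent copies of it, and
set $a_i' = \alpha_i(b+u')$. Doing this independently for each $i$ gives \eqref{eq:covariance}
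with $p_{ij} = |u_j|$.
\end{proof}

The effect of the rounding is controlled by the following estimate. Its left-hand side is a
value of a mixed characteristic polynomial in the sense of \cite{MSS2015}, but the proof does
not use that theory. The point is that the exponent involves $\tr(S^{-1}R)$ rather than $n$.

\begin{proposition}[Determinant under independent perturbations] \label{prop:determinant}
Let $R\succ0$ and $x_1,\ldots,x_n\in\R^n$, and put $S = R+\sum_ix_ix_i^*$. Let
$y_1,\ldots,y_n$ be independent centered random vectors whose covariances $\Sigma_i$ satisfy
$$
\tr(S^{-1}\Sigma_i)\le\varepsilon,
\quad
\Sigma_i\preceq\varepsilon R,
$$
where $0<\varepsilon\le1/24$. Then
\begin{align} \label{eq:determinant}
\E\det\Big(R+\sum_{i = 1}^n(x_i+y_i)(x_i+y_i)^*\Big)
\le e^{16\varepsilon\tr(S^{-1}R)}\det S.
\end{align}
\end{proposition}

\begin{proof}
We may assume that $S = I$. Let $X$ and $Y$ have columns $x_i$ and $y_i$, and put
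$D = I-X^*X\succ0$ and $d_i = D_{ii}$. Then $\sum_id_i = \tr R$ and $X^*RX = D-D^2\preceq D$.
Therefore the numbers $M_{ki} = \langle\Sigma_ix_k,x_k\rangle$ satisfy
$$
0\le M_{ki}\le\varepsilon d_k,
\quad
\sum_kM_{ki} = \tr(\Sigma_iXX^*)\le\varepsilon.
$$
It follows that the vector $\vartheta = \sum_{p\ge0}(2\varepsilon)^{-p}M^pd$ is well defined and
\begin{align} \label{eq:weights}
\vartheta_k\ge d_k,
\quad
\sum_k\vartheta_k\le2\tr R,
\quad
\sum_iM_{ki}\vartheta_i\le2\varepsilon\vartheta_k.
\end{align}

Apply the Cauchy--Binet formula to $[X+Y,R^{1/2}]$ and expand each minor by multilinearity.
Terms that involve different sets $U$ of columns of $Y$ are uncorrelated. Hence the left-hand
side of \eqref{eq:determinant} equals $\sum_{U\subset\{1,\ldots,n\}}\E\Delta_U$, where
$\Delta_U$ is the coefficient of $z^{|U|}$ in $\det(I-X_UX_U^*+zY_UY_U^*)$. Put
$D_U = I-X_U^*X_U$ and $B = X_U^*Y_U$. Since $(I-X_UX_U^*)^{-1} = I+X_UD_U^{-1}X_U^*$,
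$$
\Delta_U = \det D_U\cdot\det(Y_U^*Y_U+B^*D_U^{-1}B).
$$
If $Y_U^*Y_U$ is invertible, this expression equals
$\det(Y_U^*Y_U)\det(D_U+B(Y_U^*Y_U)^{-1}B^*)$. So it is nondecreasing in $D_U$, and by
continuity the same holds in general. Replace $D_U$ by $D_U+\Theta$, where
$\Theta = \diag(\vartheta_k)_{k\in U}$, use $(D_U+\Theta)^{-1}\preceq\Theta^{-1}$, and apply
Hadamard's inequality to both factors. This gives
$$
\Delta_U\le\prod_{i\in U}2\vartheta_i
\Big(\norm{y_i}_2^2+\sum_{k\in U}\frac{\langle x_k,y_i\rangle^2}{\vartheta_k}\Big).
$$
Put $c_i = 2\varepsilon\vartheta_i$ and $W_{ki} = 2\vartheta_iM_{ki}/\vartheta_k$. By
independence and \eqref{eq:weights},
\begin{align} \label{eq:maps}
\sum_U\E\Delta_U\le\sum_U\prod_{i\in U}\Big(c_i+\sum_{k\in U}W_{ki}\Big),
\quad
W_{ki}\le c_i,
\quad
\sum_iW_{ki}\le4\varepsilon.
\end{align}

The sum on the right is the total weight of all maps $f:U\to U\cup\{*\}$, where $i\in U$
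contributes the factor $c_i$ if $f(i) = *$, and the factor $W_{f(i)i}$ otherwise. Call $f$ a
forest if it has no cycle, fixed points being counted as cycles. Its roots are the points sent
to $*$. Given any $f$, redirect the smallest element of each cycle to $*$. Since
$W_{ki}\le c_i$, this produces a forest of no smaller weight. To recover $f$, it suffices to
know for each root whether it was redirected and, if so, to which vertex of its own tree it
pointed. Hence a forest with trees of sizes $n_1,n_2,\ldots$ has at most
$\prod_l(1+n_l)\le2^{|U|}$ preimages.

For a nonnegative vector $v$, let $F_p(v)$ be the total weight of the forests with at most $p$
levels, when the root weights are $v_i$ and the edge weights are $2W_{ki}$. We have shown that
the sum in \eqref{eq:maps} is at most $F_n(2c)$. We claim that $F_p(v)\le\exp(2\sum_iv_i)$ for
all $p$ and $v$. This is clear for $F_0 = 1$. If the set $J$ of roots is deleted from a forest,
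their children become roots. Summing over the parents gives them the weights
$v_i' = \sum_{k\in J}2W_{ki}$, and $\sum_iv_i'\le8\varepsilon|J|$. By induction,
$$
F_{p+1}(v)\le\sum_Je^{16\varepsilon|J|}\prod_{i\in J}v_i
\le\exp\Big(e^{16\varepsilon}\sum_iv_i\Big)\le\exp\Big(2\sum_iv_i\Big).
$$
Finally, $F_n(2c)\le\exp(4\sum_ic_i)\le\exp(16\varepsilon\tr R)$ by \eqref{eq:weights}.
\end{proof}

\section{The inverse-trace estimate} \label{sec:trace}

Fix an integer $1\le r\le n/4$ and a number $\theta>0$. For $A\in\cA_s$, put
$$
S_A = \Gamma AA^*\Gamma^*+\theta I,
\quad
\nu_A = \theta\tr S_A^{-1},
\quad
\Xi_{A,s} = 2\nu_A+2r+\frac{76ns\log m}{r}.
$$
The quantity $\nu_A$ is a smoothed count of the singular values of $\Gamma A$ below
$\sqrt\theta$.

\begin{lemma}[Quantized resolvents] \label{lem:resolvent}
With probability at least $1-2m^{-n}$, the following hold for all $s\ge1$ and all $A\in\cA_s$.
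\begin{enumerate}
\item[(i)] $\theta\langle S_A^{-1}g_j,g_j\rangle\le\Xi_{A,s}$ for all but at most $r$ indices $j$.
\item[(ii)] $\nu_A(\theta+32\Xi_{A,s})\ge n\theta/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s$ and $A$, and write $\Xi = \Xi_{A,s}$. Let $z_1,\ldots,z_r\in\R^m$ be deterministic and
orthonormal. Let $0\preceq Q\preceq AA^*$ be deterministic, with $Qz_l = 0$ for all $l$ and with
$AA^*-Q$ of rank at most $r$. Then $S_0 = \Gamma Q\Gamma^*+\theta I$ is independent of the
standard Gaussian vectors $\Gamma z_l$. The matrix $\theta(S_0^{-1}-S_A^{-1})$ has rank at most
$r$ and norm at most $1$, so $\theta\tr S_0^{-1}\le\nu_A+r$. Put
$$
T = \theta\sum_{l = 1}^r\langle S_0^{-1}\Gamma z_l,\Gamma z_l\rangle.
$$
Since $\E e^{t\gamma^2/4}\le e^{t/2}$ for $0\le t\le1$, we have
$\E(e^{T/4}\mid S_0)\le\exp(\frac12r\theta\tr S_0^{-1})$. By Markov's inequality,
\begin{align} \label{eq:leave-out}
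\p\{T>r\Xi\}\le\p\{T>2r\theta\tr S_0^{-1}+76ns\log m\}\le m^{-19ns}.
\end{align}

We apply \eqref{eq:leave-out} to two families of choices. First, for $J\subset\{1,\ldots,m\}$
with $|J| = r$, take the vectors $e_j$, $j\in J$, and $Q = AP_FA^*$, where
$F = \{y:(Ay)_j = 0\text{ for }j\in J\}$. Second, write
$AA^* = \sum_{i = 1}^n\sigma_i^2z_iz_i^*$ with orthonormal $z_i$. For $J\subset\{1,\ldots,n\}$
with $|J| = r$, take the vectors $z_i$, $i\in J$, and $Q = \sum_{i\notin J}\sigma_i^2z_iz_i^*$.
For a given $s$ there are at most $2m^r|\cA_s|\le m^{18ns}$ choices in all. Summing over $s$, we
see that $T\le r\Xi$ holds for every choice, except with probability $2m^{-n}$.

Since $S_0\preceq S_A$, the first family shows that every set of $r$ indices contains one with
$\theta\langle S_A^{-1}g_j,g_j\rangle\le\Xi$. This is (i). Now put $\gamma_i = \Gamma z_i$ and
$S_i = S_A-\sigma_i^2\gamma_i\gamma_i^*$ for $1\le i\le n$. In the second family,
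$S_0\preceq S_i$ for $i\in J$. So $\theta\langle S_i^{-1}\gamma_i,\gamma_i\rangle\le\Xi$ for all
but at most $r\le n/4$ indices. Moreover $\sum_i\sigma_i^2\le16n$, so $\sigma_i^2\le32$ for at
least $n/2$ indices. The Sherman--Morrison formula gives
$$
\nu_A = \sum_{i = 1}^n\big(1-\sigma_i^2\langle S_A^{-1}\gamma_i,\gamma_i\rangle\big)
= \sum_{i = 1}^n\frac1{1+\sigma_i^2\langle S_i^{-1}\gamma_i,\gamma_i\rangle}
\ge\frac n4\cdot\frac{\theta}{\theta+32\Xi},
$$
which is (ii).
\end{proof}

\begin{proposition}[Inverse-trace estimate] \label{prop:trace}
Let $m\ge n$, put $r = \lceil6(n^2\log m)^{1/3}\rceil$, and assume that $r\le n/80$. With
probability at least $1-3e^{-n}$, every invertible matrix $X = \Gamma A$ with
$\sum_i\norm{Ae_i}_1^2\le n$ satisfies
\begin{align} \label{eq:trace}
\tr(XX^*)^{-1}\ge10^{-5}n/r.
\end{align}
On the same event, $\beta_{G_m}\ge cn^{2/3}(\log m)^{-1/6}$.
\end{proposition}

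\begin{proof}
Put $\theta = 10^5r^2/n$, and note that $\log m\le r$. Fix a realization of $\Gamma$ for which
\eqref{eq:norms} and the conclusions of Lemma~\ref{lem:resolvent} hold. Suppose that
\eqref{eq:trace} fails for some $X = \Gamma A$, so that
\begin{align} \label{eq:hypothesis}
\theta\tr(XX^*)^{-1}\le r.
\end{align}
Among the matrices $\Sigma = \sum_j\lambda_jg_jg_j^*$ with $\lambda_j\ge0$ and
$\sum_j\lambda_j = \theta/8$, choose one that maximizes the determinant of
$$
S = XX^*+\theta I+\Sigma,
$$
and put $q = \tr(S^{-1}\Sigma)$. By Lemma~\ref{lem:covariance}(ii),
$\langle S^{-1}g_j,g_j\rangle\le8q/\theta$ for every $j$. Set
$$
s = \left\lceil\frac{n(q+r)}{r^2}\right\rceil.
$$
Then $n/r\le s\le2n(q+r)/r^2$ and $s\theta\ge10^5(q+r)$.

Let $A'\in\cA_s$ be the random matrix of Lemma~\ref{lem:quantization}, and put $X' = \Gamma A'$
and $S' = X'X'^*+\theta I+\Sigma$. The expectations below are taken over $A'$ only. The $i$-th
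column of $X'-X$ has covariance $\Sigma_i\preceq s^{-1}\sum_jp_{ij}g_jg_j^*$. By
\eqref{eq:covariance} and \eqref{eq:norms},
$$
\tr(S^{-1}\Sigma_i)\le\frac{8q}{s\theta}\le\frac1{100},
\quad
\norm{\Sigma_i}_\op\le\frac1{s^2}\max_{|J|\le s}\norm{\Gamma_J}_\op^2
\le\frac{15(n+s\log m)}{s^2}\le\frac\theta{100}.
$$
Apply Proposition~\ref{prop:determinant} with $R = \theta I+\Sigma$ and $\varepsilon = 1/100$.
Since $\tr(S^{-1}R)\le r+q$ by \eqref{eq:hypothesis}, we get
\begin{align} \label{eq:det-upper}
\E\det S'\le e^{0.16(q+r)}\det S.
\end{align}
In the other direction, each $n\times n$ minor of $[X',(2\Sigma)^{1/2}]$ has as its mean the
corresponding minor of $[X,(2\Sigma)^{1/2}]$. The Cauchy--Binet formula and Jensen's inequality
give the first inequality in
\begin{align} \label{eq:det-lower}
\E\det(X'X'^*+2\Sigma)\ge\det(XX^*+2\Sigma)\ge e^{-r}\det(S+\Sigma)\ge e^{-r}2^q\det S.
\end{align}
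The second follows from \eqref{eq:hypothesis}. The third holds because the eigenvalues of
$S^{-1}\Sigma$ lie in $[0,1]$ and have sum $q$. By \eqref{eq:det-upper} and
\eqref{eq:det-lower}, some realization $A'\in\cA_s$ satisfies
\begin{align} \label{eq:ratio}
\frac q2-2r\le\log\frac{\det(S'+\Sigma-\theta I)}{\det S'}\le q'-p',
\quad\text{where}\quad
q' = \tr(S'^{-1}\Sigma),
\quad
p' = \theta\tr S'^{-1}.
\end{align}

Fix this realization, and write $\nu = \nu_{A'}$ and $\Xi = \Xi_{A',s}$. The choices of $r$ and
$s$ give
$$
\Xi\le2\nu+2r+\frac{152n^2\log m}{r^3}(q+r)\le2\nu+3r+q.
$$
In the sum $q' = \sum_j\lambda_j\langle S'^{-1}g_j,g_j\rangle$ every term is at most $1$, and
$S' = S_{A'}+\Sigma\succeq S_{A'}$. Hence Lemma~\ref{lem:resolvent}(i) yields $q'\le r+\Xi/8$.
With $T = S_{A'}^{-1/2}\Sigma S_{A'}^{-1/2}$, the inequality $\theta S_{A'}^{-1}\preceq I$ also
gives
$$
\nu-p' = \tr\big(\theta S_{A'}^{-1}T(I+T)^{-1}\big)\le\tr\big(T(I+T)^{-1}\big) = q'.
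$$
Substituting in \eqref{eq:ratio},
$$
\frac q2-2r\le2q'-\nu\le\frac{11r}4+\frac q4-\frac\nu2.
$$
Thus $q+2\nu\le19r$, and so $\nu\le10r$ and $\Xi\le22r$. Now Lemma~\ref{lem:resolvent}(ii) and
$r\le n/80$ imply
$$
\frac{n\theta}4\le10r(\theta+704r)\le\frac{n\theta}8+7040r^2.
$$
This is impossible, because $n\theta/8 = 12500r^2$. We have proved \eqref{eq:trace}.

Finally, let $X\in\cB(G_m)$, and write $X = \Gamma A$ with the columns of $A$ in $B_1^m$.
Multiply the $i$-th column by $\sqrt{\omega_i}$, where
$\omega_i = n\norm{X^{-*}e_i}_2/\beta(X)$. Since $\sum_i\omega_i = n$, \eqref{eq:trace} applies
to the rescaled matrix, and it reads
$$
\frac{\beta(X)^2}n = \sum_i\frac{\norm{X^{-*}e_i}_2^2}{\omega_i}\ge10^{-5}\frac nr.
$$
Hence $\beta_{G_m}\ge cn/\sqrt r$.
\end{proof}

\section{A penalized position of maximal determinant} \label{sec:position}

We turn to the upper bound. A basis of maximal determinant in $K$ has properties (i) and (ii)
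below. The penalized problem keeps these properties and adds (iii), which limits the action on
$K$ of functionals with small $\ell_1$ norm.

\begin{proposition}[Penalized position] \label{prop:position}
Every origin-symmetric convex body in $\R^n$ has a linear image $K$ with the following
properties, for all $1\le k\le n$ and all $n\times k$ matrices $V$ with columns in $K$.
\begin{enumerate}
\item[(i)] $\sigma_K(I)^2\le3n$.
\item[(ii)] Every $k\times k$ minor of $V$ has modulus at most $1$. In particular,
$\det(V^*V)\le\binom nk$.
\item[(iii)] If the columns of an $n\times k$ matrix $B$ lie in $B_2^n\cap n^{5/24}B_1^n$, then
$|\det(B^*V)|\le(e^2n^{1/8})^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $t = n^{1/8}$ and $\kappa = n^{-1/12}$. Consider all representations
$$
X = X_0+\sum_{l = 1}^\ell v_lb_l^*,
\quad
\ell\ge0,
\quad
X_0e_i\in K,
\quad
v_l\in K,
\quad
\norm{b_l}_2\le1/t,
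$$
and maximize
$$
\Psi = \log|\det X|-\ell-\kappa\sum_{l = 1}^\ell\norm{b_l}_1.
$$
Let $\Delta$ be the largest determinant of $n$ points of $K$. Write $V_0 = [v_1 \cdots v_\ell]$
and $B_0 = [b_1 \cdots b_\ell]$, so that $X = [X_0,V_0][I,B_0]^*$. By the Cauchy--Binet formula,
$|\det X|$ is at most $\Delta$ times the sum of the moduli of all square minors of $B_0$, the
empty minor included. By the Cauchy--Schwarz and Hadamard inequalities, the minors taken from a
given set of $j$ columns contribute at most
$$
\binom nj^{1/2}t^{-j}\le(1+t^{-2})^{n/2}\le e^{n/(2t^2)}.
$$
Hence $|\det X|\le2^\ell e^{n/(2t^2)}\Delta$. Since the value $\Psi = \log\Delta$ occurs for
$\ell = 0$, only finitely many $\ell$ compete, and the maximum is attained. At a maximizer,
\begin{align} \label{eq:load}
\kappa\sum_{i = 1}^n\omega_i\le\frac n{2t^2},
\quad\text{where}\quad
\omega_i = \sum_{l = 1}^\ell|\langle b_l,e_i\rangle|.
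\end{align}
Replacing $K$ by $X^{-1}K$, we may assume that the maximizer is $X = I$.

We may replace the columns of $X$ indexed by a set $J$ with arbitrary points of $K$. To do so,
put these points in $X_0$ and set the coordinates in $J$ of every $b_l$ equal to zero. The
penalty then decreases by $\kappa\sum_{i\in J}\omega_i$. So the modulus of the determinant
cannot increase, which proves (ii).

Next, $\norm{e_i}_K\le1+\omega_i$. Replacing the $i$-th column by $e_i/(1+\omega_i)$ shows that
$\kappa\omega_i\le\log(1+\omega_i)\le\sqrt{\omega_i}$, and hence $\omega_i\le\kappa^{-2}$. By
\eqref{eq:load}, $\sum_i\omega_i^2\le n/(2\kappa^3t^2) = n/2$. This proves (i).

For (iii), let $\mathcal E = \diag(\varepsilon_1,\ldots,\varepsilon_k)$ be a matrix of signs,
and add to the representation the $k$ rank-one terms of $t^{-1}V\mathcal EB^*$. As
$\kappa n^{5/24}/t = 1$, the penalty increases by at most $2k$. Therefore
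$$
|\det(I_k+t^{-1}B^*V\mathcal E)| = |\det(I_n+t^{-1}V\mathcal EB^*)|\le e^{2k}.
$$
The average of $\varepsilon_1\cdots\varepsilon_k\det(I_k+t^{-1}B^*V\mathcal E)$ over all signs
equals $t^{-k}\det(B^*V)$, and (iii) follows.
\end{proof}

We shall use these determinant bounds through the Kolmogorov widths of a compact set $\Omega$,
$$
w_k(\Omega) = \min_{\dim F\le k}\max_{x\in\Omega}\dist(x,F).
$$
They satisfy
\begin{align} \label{eq:widths}
w_{k+l}(\Omega+\Omega')\le w_k(\Omega)+w_l(\Omega'),
\quad
w_k(TB_2^n)^2\le\frac{\norm{T}_\HS^2}k,
\quad
w_k(\Omega)^{2k}\le\max_V\det(V^*V),
\end{align}
where $V$ runs over the $n\times k$ matrices with columns in $\Omega$. The first inequality is
immediate, and the second comes from the singular value decomposition. For the third, choose
each column of $V$ as far as possible from the span of the preceding ones. In particular,
Proposition~\ref{prop:position}(ii) gives
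\begin{align} \label{eq:width-K}
w_k(K)^2\le en/k
\quad(1\le k\le n).
\end{align}
Together with Lemma~\ref{lem:completion}, this already recovers the bound $Cn^{2/3}$ of
\cite{FriedlandNaorYoussef2026}.

\section{The thresholded rotation} \label{sec:rotation}

Throughout this section $K$ is in the position of Proposition~\ref{prop:position}, and
$$
r = (n^2\log n)^{1/3},
\quad
\tau = \frac nr,
\quad
\Lambda = \frac{r^2}n,
\quad
a = \frac1{400},
\quad
k = \lfloor n^{2/3-a}\rfloor.
$$
Our aim is to bound the distance by $C\sqrt{n\tau} = Cn^{2/3}(\log n)^{-1/6}$.

Let $M = \E\xi\xi^*$ maximize $\det(I+\Lambda M)$ over $\cM(K)$, and put $R = \Lambda M$. The
$j$-th elementary symmetric function of the eigenvalues of $M$ equals $\E\det(V^*V)/j!$, where
$V$ consists of $j$ independent copies of $\xi$. By Proposition~\ref{prop:position}(ii),
$$
\det(I+R)\le\sum_{j\ge0}\frac{(n\Lambda)^j}{j!^2}\le e^{2r}.
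$$
Hence $\tr(R(I+R)^{-1})\le2r$, and Lemma~\ref{lem:covariance}(ii) gives
\begin{align} \label{eq:ellipsoid}
\langle(I+R)^{-1}x,x\rangle\le2\tau
\quad(x\in K).
\end{align}
Let $H$ be the spectral subspace of $R$ for $[1,\infty)$, and put $P = P_H$ and $h = \dim H$.
Then $h\le4r$, and $K\subset2\sqrt\tau B_2^n+H$ by \eqref{eq:ellipsoid}. If
$h\le n^{2/3}/\log n$, the desired bound follows from Lemma~\ref{lem:completion} with $X = I$.
We therefore assume that
\begin{align} \label{eq:h}
n^{2/3}/\log n<h\le4r.
\end{align}

Put $L = \sqrt{a\log n}$ and $\lambda = 1/\p\{|\gamma|>L\}\le n^a$, and define
$$
\phi(t) = \lambda\sgn(t)(|t|-L)_+,
\quad
\psi(t) = \phi(t)-t.
$$
The function $\phi$ is $\lambda$-Lipschitz, and $\E\gamma\phi(\gamma) = \E\phi'(\gamma) = 1$.
Since $|\phi(t)|\le t\phi(t)/L$, we have $\E|\phi(\gamma)|\le1/L$. The function $\psi$ is odd,
$\E\gamma\psi(\gamma) = 0$, and $\E\psi(\gamma)^2\le\E\phi(\gamma)^2\le\lambda^2$. So its Hermite
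expansion starts in degree $3$. Consequently, jointly Gaussian standard variables
$\gamma,\gamma'$ with correlation $\rho$ satisfy
\begin{align} \label{eq:hermite}
|\E\psi(\gamma)\psi(\gamma')|\le\lambda^2|\rho|^3\le\lambda^2\rho^2.
\end{align}

Recall that $\zeta = M^{-1/2}\xi$. The vector $P\zeta$ is isotropic in $H$; write
$P\zeta = \norm{P\zeta}_2\hat\zeta$ with $\hat\zeta$ a unit vector of $H$. Let $\chi$ be
independent of $\xi$ and distributed as the length of a standard Gaussian vector in $H$, and
put $\bar\chi = \E\chi$. Then $\bar\chi^2\ge h-1\ge h/2$. For a Lipschitz function $f$ and
$u\in H$, define
$$
T_f(u) = \bar\chi^{-1}\E_{\xi,\chi}\left[\norm{P\zeta}_2f(\chi\langle\hat\zeta,u\rangle)\zeta\right]\in\R^n.
$$
For $f(t) = t$ this is $\E\langle\zeta,u\rangle\zeta = u$. Hence $T_\phi(u) = u+T_\psi(u)$.

Put
$$
d_i = \norm{Pe_i}_2^2,
\quad
J = \left\{i:d_i\ge\frac h{n\log n}\right\},
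\quad
u_i = \frac{Pe_i}{\sqrt{d_i}}
\quad(i\in J),
$$
and note that $\sum_id_i = h$. Let $O$ be a Haar distributed orthogonal map of $H$. Let $Z$ be
the $n\times n$ matrix with $Ze_i = \sqrt{d_i}T_\psi(Ou_i)$ for $i\in J$ and $Ze_i = 0$
otherwise. The corrected matrix is
\begin{align} \label{eq:corrected}
X = I+3R^{1/2}(OP+Z).
\end{align}
The term $OP$ supplies the missing directions. The next two lemmas show that adding $Z$ makes
the columns short in the norm of $K$, and that $Z$ is small on $K$.

\begin{lemma}[Norms of the columns] \label{lem:columns}
With probability at least $2/3$, $\sigma_K(X)\le C\sqrt n$.
\end{lemma}

\begin{proof}
If $i\notin J$, then $\norm{M^{1/2}(OP+Z)e_i}_K^2\le d_i$ by Lemma~\ref{lem:covariance}(i). The
sum over such $i$ is at most $h/\log n$. If $i\in J$, then
$(OP+Z)e_i = \sqrt{d_i}T_\phi(Ou_i)$. Since $M^{1/2}\zeta = \xi\in K$,
$$
\norm{M^{1/2}T_\phi(Ou_i)}_K\le\bar\chi^{-1}\E_\chi\Phi(\chi Ou_i),
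\quad\text{where}\quad
\Phi(g) = \E_\xi\left[\norm{P\zeta}_2|\phi(\langle\hat\zeta,g\rangle)|\right].
$$
Let $g$ be a standard Gaussian vector in $H$; this is also the law of $\chi Ou_i$. We have
$\E\Phi(g)\le\sqrt h/L$. Moreover $\Phi$ is $\lambda$-Lipschitz, because
$$
|\Phi(y)-\Phi(y')|\le\lambda\E|\langle P\zeta,y-y'\rangle|\le\lambda\norm{y-y'}_2.
$$
By Jensen's inequality and \eqref{eq:h},
$$
\E_O\norm{M^{1/2}T_\phi(Ou_i)}_K^2\le\frac2h\E\Phi(g)^2
\le\frac2h\left(\frac h{L^2}+\lambda^2\right)\le\frac4{L^2}.
$$
Summing over $i$, and using $\Lambda h\le4n\log n$, we obtain
$$
\E_O\sigma_K(X-I)^2\le9\Lambda\left(\frac h{\log n}+\frac{4h}{L^2}\right)\le Cn.
$$
Conclude by Markov's inequality and Proposition~\ref{prop:position}(i).
\end{proof}

\begin{lemma}[Width of the error] \label{lem:error}
With probability at least $2/3$, $w_{4k}(ZK)^2\le n^{-2a}\tau$.
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector in $H$. Define a deterministic matrix $N\succeq0$ by
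$$
N_{ij} = \lambda^{-2}\sqrt{d_id_j}\,\E\psi(\langle g,u_i\rangle)\psi(\langle g,u_j\rangle)
\quad(i,j\in J),
$$
all other entries being zero. Then $\tr N\le h$. For $y\in\R^n$,
$$
Zy = \bar\chi^{-1}\E_{\xi,\chi}[\eta\zeta],
\quad\text{where}\quad
\eta = \norm{P\zeta}_2\sum_{i\in J}y_i\sqrt{d_i}\psi(\langle\chi O^*\hat\zeta,u_i\rangle).
$$
Since $\E\zeta\zeta^*\preceq I$, we have
$\norm{\E_{\xi,\chi}[\eta\zeta]}_2^2\le\E_{\xi,\chi}\eta^2$. For fixed $\xi$, the vector
$\chi O^*\hat\zeta$ is distributed as $g$. Therefore
\begin{align} \label{eq:error-covariance}
\E_O\norm{Zy}_2^2\le\bar\chi^{-2}h\lambda^2\langle Ny,y\rangle\le2\lambda^2\langle Ny,y\rangle.
\end{align}

We first show that $NK$ has small width. For $i\in J$, write the $i$-th row of $N$ as
$\sqrt{d_i}b_i^*$. By \eqref{eq:hermite}, the $j$-th coordinate of $b_i$ has modulus at most
$\sqrt{d_j}\langle u_i,u_j\rangle^2$ for $j\in J$, and it vanishes otherwise. Also
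$$
\sum_{j\in J}d_j\langle u_i,u_j\rangle^2\le\sum_{j = 1}^n\langle u_i,e_j\rangle^2 = 1.
$$
Hence, by the definition of $J$ and \eqref{eq:h},
$$
\norm{b_i}_2\le1,
\quad
\norm{b_i}_1\le\sqrt{\frac{n\log n}h}\le n^{1/6}\log n\le n^{5/24}.
$$
Let $V$ have $k$ columns in $K$. The Cauchy--Binet formula and
Proposition~\ref{prop:position}(iii) give
$$
\det\big((NV)^*NV\big)\le(e^2n^{1/8})^{2k}\sum_{J'\subset J,\,|J'| = k}\ \prod_{i\in J'}d_i
\le(e^2n^{1/8})^{2k}\frac{h^k}{k!}.
$$
By \eqref{eq:widths}, it follows that
\begin{align} \label{eq:width-NK}
w_k(NK)^2\le e^5n^{1/4}h/k\le n^{1/4+a+o(1)}.
\end{align}

Next we enclose $K$ in a deterministic set on which \eqref{eq:error-covariance} is effective.
Let $Q$ be the spectral projection of $N$ for $[n^{-13a},\infty)$, and let $Q^\perp = I-Q$. Then
$Q = N'N$ for a matrix $N'$ with $\norm{N'}_\op\le n^{13a}$, and so
$w_k(QK)\le n^{13a}w_k(NK)$. Put $k_1 = \lfloor n^{2/3+6a}\rfloor$. By \eqref{eq:width-K}, there
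are subspaces $F_0\subset F$, of dimensions at most $k$ and $k+k_1$, such that every $x\in K$
lies within $\sqrt{en/k}$ of $F_0$ and within $\sqrt{en/k_1}$ of $F$. The decomposition
$$
x = Qx+Q^\perp P_{F_0}x+Q^\perp P_F(x-P_{F_0}x)+Q^\perp P_{F^\perp}x
$$
shows that, for some subspace $E$ of dimension at most $2k$,
$$
K\subset E+\rho_1B_2^n+\rho_2Q^\perp P_FB_2^n,
\quad
\rho_1 = n^{13a}w_k(NK)+\sqrt{\frac{en}{k_1}},
\quad
\rho_2 = \sqrt{\frac{en}k}.
$$
Since $1/4+27a\le1/3-6a$, \eqref{eq:width-NK} gives $\rho_1^2\le n^{1/3-6a+o(1)}$. Also
$\rho_2^2\le n^{1/3+a+o(1)}$. By \eqref{eq:widths} and \eqref{eq:error-covariance},
\begin{align*}
\E_Ow_{4k}(ZK)^2
&\le\frac2k\E_O\left(\rho_1^2\norm{Z}_\HS^2+\rho_2^2\norm{ZQ^\perp P_F}_\HS^2\right) \\
&\le\frac{4\lambda^2}k\left(\rho_1^2h+\rho_2^2n^{-13a}(k+k_1)\right)
\le n^{1/3-3a+o(1)}.
\end{align*}
All the $o(1)$ terms are independent of $K$, and $\tau = n^{1/3-o(1)}$. Markov's inequality
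finishes the proof.
\end{proof}

\begin{proposition}[The general upper bound] \label{prop:upper}
Every origin-symmetric convex body $K\subset\R^n$ satisfies
$$
\dbm(K,B_1^n)\le Cn^{2/3}(\log n)^{-1/6}.
$$
\end{proposition}

\begin{proof}
We may assume that $K$ is as above and that \eqref{eq:h} holds. Fix $O$ for which the
conclusions of Lemmas~\ref{lem:columns} and~\ref{lem:error} both hold. There is an orthogonal
projection $\Pi_1$ of corank at most $4k$ such that $\norm{\Pi_1Zx}_2^2\le n^{-2a}\tau$ on $K$.
In particular,
$$
\norm{\Pi_1ZR^{1/2}}_\HS^2 = \Lambda\E\norm{\Pi_1Z\xi}_2^2\le n^{-2a}r.
$$
So there is an orthogonal projection $\Pi_2$ of corank at most $k$ with
$\norm{\Pi_2\Pi_1ZR^{1/2}}_\op^2\le n^{-2a}r/k = o(1)$. Put $\tilde Z = \Pi_2\Pi_1Z$. Then
$Z-\tilde Z$ has rank at most $5k$, and
\begin{align} \label{eq:small-error}
\norm{\tilde ZR^{1/2}}_\op\le\frac1{24},
\quad
\norm{\tilde Zx}_2\le\frac{\sqrt\tau}2
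\quad(x\in K).
\end{align}

The matrix $Y = I+3R^{1/2}OP$ is the identity on $H^\perp$, where $R\preceq I$. On $H$, where
$R\succeq I$, it equals $R^{1/2}(R^{-1/2}+3O)$, and the singular values of the second factor are
at least $2$. Hence
$$
\norm{Y^{-1}R^{1/2}}_\op\le1,
\quad
\norm{Y^{-1}(I+R)^{1/2}}_\op\le\sqrt2.
$$
Let $x\in K$, and put $y = Y^{-1}x$ and $T = 3Y^{-1}R^{1/2}$. Then $\norm{T}_\op\le3$, and
$\norm{y}_2\le2\sqrt\tau$ by \eqref{eq:ellipsoid}. The identity $Y^{-1} = I-3R^{1/2}OPY^{-1}$
and \eqref{eq:small-error} give
$$
\norm{\tilde Zy}_2\le\frac{\sqrt\tau}2+\frac{3\norm{y}_2}{24}\le\sqrt\tau,
\quad
\norm{\tilde ZT}_\op\le\frac{3+3\norm{T}_\op}{24}\le\frac12.
$$
Consequently $y' = y-T(I+\tilde ZT)^{-1}\tilde Zy$ satisfies $\norm{y'}_2\le8\sqrt\tau$ and
$(I+T\tilde Z)y' = y$. By \eqref{eq:corrected},
$$
x = Y(I+T\tilde Z)y' = Xy'+3R^{1/2}(\tilde Z-Z)y'.
$$
Thus $K\subset8\sqrt\tau XB_2^n+F$, where $F$ is the range of $R^{1/2}(\tilde Z-Z)$ and has
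dimension at most $5k$. Lemmas~\ref{lem:completion} and~\ref{lem:columns} yield
$$
\dbm(K,B_1^n)\le16\sqrt\tau\sigma_K(X)+20k\le C\sqrt{n\tau},
$$
as required.
\end{proof}

\section{Many generators and the proofs of the theorems} \label{sec:proofs}

When $m$ is polynomial in $n$, the upper bound in Theorem~\ref{thm:gaussian} is a case of
Proposition~\ref{prop:upper}. For larger $m$, the saving comes directly from the ball in
\eqref{eq:inradius}.

\begin{proposition}[Many generators] \label{prop:many}
If $n^2\le m\le e^n$, then $\dbm(G_m,B_1^n)\le Cn^{2/3}(\log m)^{-1/6}$ with probability at
least $1-4e^{-n}$.
\end{proposition}

\begin{proof}
Put $r = \lceil(n^2\log m)^{1/3}\rceil$ and $\theta = r^2/n$, so that $\log m\le r\le n$. Write
$G = [g_1 \cdots g_n] = (GG^*)^{1/2}U$ with $U$ orthogonal, and set
$$
X = (GG^*+\theta I)^{1/2}U,
\quad
\nu = \theta\norm{X^{-1}}_\HS^2 = \sum_{i = 1}^n\frac\theta{\sigma_i^2+\theta},
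$$
where $\sigma_i$ are the singular values of $G$. Let $G_0$ consist of $n-r$ rows of $G$.
Interlacing and the formula for the mean of an inverse Wishart matrix give
$$
\E\nu\le r+\theta\E\tr(G_0G_0^*)^{-1} = r+\theta\frac{n-r}{r-1}\le3r.
$$
By the Hoffman--Wielandt inequality for singular values, $\sqrt\nu$ is a
$\theta^{-1/2}$-Lipschitz function of $G$. Hence $\nu\le8r$, except with probability
$e^{-r\theta/2}\le e^{-n}$. In that case
$$
\norm{X-G}_\HS^2 = \sum_i\Big(\sqrt{\sigma_i^2+\theta}-\sigma_i\Big)^2\le\theta\nu\le64n\log m.
$$
If \eqref{eq:inradius} also holds, then $\sigma_{G_m}(X)\le33\sqrt n$.

For $j\le n$ we have $\norm{X^{-1}g_j}_2\le1$. Condition on $G$ with $\nu\le8r$. Then
$\norm{X^{-1}}_\HS\le\sqrt{8n/r}$ and $\norm{X^{-1}}_\op\le\theta^{-1/2}$. So the independent
events $\{\norm{X^{-1}g_j}_2>5\sqrt{n/r}\}$, $j>n$, have probability at most $e^{-2r}$ each. The
probability that $k = \lceil\sqrt n\rceil$ of them occur is at most $(me^{-2r})^k\le e^{-n}$.
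Otherwise $G_m\subset5\sqrt{n/r}XB_2^n+F$, where $F$ is spanned by fewer than $k$ generators.
Lemma~\ref{lem:completion} then bounds the distance by $330n/\sqrt r+4k\le Cn/\sqrt r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaussian}]
Suppose first that $m>e^n$, so that $\rho(n,m) = \sqrt n$. By Lemma~\ref{lem:norms}, with
probability at least $1-2e^{-n}$,
$$
\tfrac14\sqrt{\log m}\,B_2^n\subset G_m\subset\sqrt{30\log m}\,B_2^n.
$$
Both bounds now follow from the classical identity $\dbm(B_2^n,B_1^n) = \sqrt n$.

Now let $m\le e^n$, so that $\rho(n,m) = n^{2/3}(\log m)^{-1/6}$. The upper bound follows from
Proposition~\ref{prop:upper} if $m\le n^2$, and from Proposition~\ref{prop:many} otherwise. For
the lower bound, by Lemma~\ref{lem:empirical} it is enough to show that
$\beta_{G_m}\ge c\rho(n,m)$ with probability at least $1-3e^{-n}$. If
$\lceil6(n^2\log m)^{1/3}\rceil\le n/80$, this is Proposition~\ref{prop:trace}. Otherwise
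$\log m\ge cn$, and hence $\rho(n,m)\le C\sqrt n$. On the event \eqref{eq:norms}, every column of
$X\in\cB(G_m)$ has length at most $\sqrt{30n}$. Since $\langle X^{-*}e_i,Xe_i\rangle = 1$, we
get $\beta(X)\ge\sqrt{n/30}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $n$, the upper bound is Proposition~\ref{prop:upper}, and the lower bound is
Theorem~\ref{thm:gaussian} with $\delta = 1$ and $m = 2n$. The finitely many remaining
dimensions are covered by adjusting the constants, since $1\le R_1(n)\le n$.
\end{proof}

\end{document}
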